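\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}

\title[Lattice actions in the critical dimension]{Transverse entropy and the classification of higher-rank lattice actions in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

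\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$ whose simple factors have real rank at least two, and let $v(G)$ be the least dimension of a flag manifold of $G$. We classify the $C^r$ actions of $\Gamma$, $r>1$, on closed connected manifolds of dimension $v(G)$. Such an action either preserves a Riemannian metric or is a lift of the standard action on a flag manifold to a finite cover. This was known for lattices in $\mathrm{SL}(n,\R)$.

The main tool is a transverse entropy formula that requires only subexponential control of the transverse geometry. It allows us to treat Lyapunov exponents of any multiplicity, one dimension at a time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Throughout, $G$ is a connected semisimple Lie group with finite center whose simple factors all have real rank at least $2$, and $\Gamma\subset G$ is an irreducible lattice. We consider an action $\alpha:\Gamma\to\mathrm{Diff}^r(M)$, $1<r\leq\infty$, on a closed connected manifold $M$. Let $v(G)$ be the least codimension of a proper parabolic subgroup $Q\subset G$. The lattice acts on $G/Q$ without preserving any Riemannian metric. In the Zimmer program \cite{Zimmer}, $v(G)$ is the \emph{critical dimension}: it is expected to be the first dimension with non-isometric actions, and the flag manifolds are expected to account for all of them in that dimension.

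Brown, Fisher and Hurtado \cite{BFH1,BFH2} proved that there are no non-isometric actions below $v(G)$ when $G$ is split. They used a theorem of Brown, Rodriguez Hertz and Wang \cite{BRHW1}, by which a root that is not positively proportional to a Lyapunov exponent gives invariance of a measure. That theorem does not detect the dimensions of root spaces. An, Brown and Zhang \cite{ABZ} reached $v(G)$ for complex groups and several further families, partly through a measure rigidity argument for one-dimensional coarse Lyapunov spaces.

Less is known in the critical dimension itself. For lattices in $\mathrm{SL}(n,\R)$, Brown, Rodriguez Hertz and Wang \cite{BRHW3} showed that an action with infinite image on an $(n-1)$-manifold is a projective action on $\R P^{n-1}$ or $S^{n-1}$. Rodriguez Hertz and Wang \cite{RHW} study real-analytic actions of the same lattices one dimension higher. There are also classifications of actions that preserve a complex, projective or conformal structure \cite{CZ,Pec}. To our knowledge, without such a structure the classification has remained open for the other groups $G$. We prove it for all of them.

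\begin{maintheorem}
Suppose that $\dim M=v(G)$. Then exactly one of the following holds.
\begin{itemize}
\item[(1)] The action $\alpha$ preserves a continuous Riemannian metric.
\item[(2)] There are a parabolic subgroup $Q\subset G$ of codimension $v(G)$ and a finite covering $\psi:M\to G/Q$, which is a local $C^r$ diffeomorphism, such that $\psi(\alpha(\gamma)p)=\gamma\psi(p)$ for all $\gamma\in\Gamma$ and $p\in M$.
\end{itemize}
\end{maintheorem}

Our transverse entropy formula is in the spirit of Tong's work \cite{Tong2} on the Ledrappier--Young formula for $C^1$ diffeomorphisms with dominated splitting; see also its sequel \cite{Tong3}. There, two consecutive unstable foliations are compared across an exponent of multiplicity one. The holonomies are not Lipschitz, but their H\"older exponent can be taken arbitrarily close to $1$, and the resulting loss disappears from the transverse entropy formula in the limit. In our setting, the loss of Lipschitz control has a different cause. Along the wall of a root, the derivative cocycle has zero exponents on the relevant Oseledets space but may be unbounded.

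\subsection{Resonance and invariant measures}
Fix an Iwasawa decomposition $G=KAN$. Let $C$ be the centralizer of $A$ in $K$, and put $P=CAN$. We write $\fg^\beta$ for the root space of a restricted root $\beta$, and we regard linear functionals on $\mathrm{Lie}(A)$ as functions on $A$.

The \emph{suspension} is $X=(G\times M)/\Gamma$, where $(g,p)\gamma=(g\gamma,\alpha(\gamma)^{-1}p)$. It is a $G$-space that fibers over $G/\Gamma$, with projection $\pi$ and fiber $M$. Let $\mu$ be an $A$-invariant, $A$-ergodic probability measure on $X$ that projects to the Haar measure. The tangent bundle of the fibers has an Oseledets splitting $\bigoplus E^\lambda$, indexed by linear functionals $\lambda$. We put $E^\lambda=0$ if $\lambda$ is not an exponent. The following theorem holds for any $\dim M$.

\begin{theorem}[Resonance with multiplicities]\label{resonance}
Let $\fh$ be the Lie algebra of the stabilizer of $\mu$ in $G$. For every restricted root $\beta$,
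\[
\dim\fg^\beta-\dim(\fh\cap\fg^\beta)\leq\dim E^\beta .
\]
\end{theorem}

We use it to identify $M$ from a single measure.

\begin{theorem}[Classification]\label{classification}
Suppose that $\dim M\leq v(G)$, and that some $P$-invariant probability measure on $X$ is not $G$-invariant. Then $\dim M=v(G)$ and alternative (2) holds.
\end{theorem}

Let $n(G)$ be the least dimension of a nontrivial real representation of $\fg=\mathrm{Lie}(G)$. One has $n(G)>v(G)$ by \cite[Lemma 6.2]{Stuck}. We quote the following reduction, which rests on \cite{BFH1,BFH2}.

\begin{theorem}[{\cite[Theorem 3.1]{ABZ}}]\label{reduction}
If $\dim M<n(G)$ and every $P$-invariant probability measure on $X$ is $G$-invariant, then $\alpha$ preserves a continuous Riemannian metric.
\end{theorem}

Theorems \ref{classification} and \ref{reduction} imply the Main Theorem. The two alternatives exclude each other because $\Gamma$ preserves no probability measure on $G/Q$. The equality $\dim M=v(G)$ in Theorem \ref{classification} is a necessary step of the classification. For general $G$ it cannot be quoted from \cite{BFH2,ABZ}, so we prove it here.

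\subsection{Examples}
Isometric actions of non-uniform lattices have finite image, by Margulis' superrigidity theorem; see \cite[Section 1.5]{BFH2}. The Main Theorem therefore gives, for instance, the following.

\begin{corollary}
Let $n\geq3$, and suppose that $\alpha$ has infinite image.
\begin{itemize}
\item[(a)] If $\Gamma=\mathrm{Sp}(2n,\Z)$ and $\dim M=2n-1$, then $\alpha$ is $C^r$ conjugate to the projective action on $\R P^{2n-1}$ or to a lift of it to $S^{2n-1}$.
\item[(b)] If $\Gamma=\mathrm{SL}(n,\Z[i])$ and $\dim M=2n-2$, then $\alpha$ is $C^r$ conjugate to the standard action on $\mathbb CP^{n-1}$ or on its dual.
\end{itemize}
\end{corollary}

\bigskip
\textbf{Strategy of proof:}
We pass to a flag bundle, on which an unstable leaf is described by a chain of one-dimensional fiber coordinates $v$. We then follow how the displacement $u$ in a root space depends on these coordinates. The key statement, Theorem \ref{rigidity}, is that if $u$ is a function of $v$, then it is a linear function. So each fiber dimension accounts for at most one dimension of one root space.

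Theorem \ref{rigidity} uses recurrence along a wall, as in Katok--Spatzier \cite{KS} and, in the non-uniform setting, \cite{KKRH,ABZ}. That method needs an isometric action and a locally finite measure, and we start with neither. The transverse entropy formula and a covering argument produce an invariant norm. A reverse martingale produces the measure.

In the critical dimension, Theorem \ref{resonance} determines all the exponents, and $\mu$ has finitely many atoms on each fiber, as in \cite{BRHW3}. An argument modeled on Margulis' proof of superrigidity \cite{Margulis} shows that one coordinate of the map to $G/Q$ is smooth. Translating this coordinate by $Q$ gives smoothness of the whole map.

\bigskip
\textbf{Organization:}
Section \ref{geometry} constructs coordinates on unstable leaves. Section \ref{entropy} proves the transverse entropy formula, and Section \ref{secrigidity} proves the rigidity of dependent coordinates. Theorems \ref{resonance} and \ref{classification} are proved in Sections \ref{secresonance} and \ref{secclass}.

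\section{Geometry preparation}\label{geometry}

In this section $\mu$ is as in Theorem \ref{resonance}, and $\kappa=\min\{r-1,1\}$. We fix $a\in A$ on which the roots, the nonzero exponents and $0$ take distinct values whenever they are distinct functionals. Let $U\subset G$ be the horospherical subgroup expanded by $a$.

\subsection{Growth along orbits}
A Dirichlet fundamental domain identifies $X$ measurably with $G/\Gamma\times M$. By \cite{LMR}, an element $g$ then acts on the fiber over $\omega$ by some $\alpha(\gamma)$, where the word length of $\gamma$ is $O(1+d(e,g)+d(\omega_0,\omega))$. The function $d(\omega_0,\cdot)$ has moments of all orders; see \cite{BRHW1,BFH2}. Hence the following holds for almost every $\omega$.
\begin{itemize}
\item[(T)] If $g_n$ is a bounded sequence in $G$, then the map induced by $g_n$ on the fiber over $a^{-n}\omega$, and its inverse, have $C^s$ norm $\e^{o(n)}$ for each finite $s\leq r$. The map induced by $a^n$ on that fiber has Lipschitz constant $\e^{O(n)}$.
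\end{itemize}

\subsection{Transverse coordinates}
Let $\lambda_1>\lambda_2>\cdots$ be the values of the exponents at $a$, and let $\lambda_m$ be the last positive one. Denote the Oseledets spaces by $E^l$ and the projections onto them by $\pi^l$. For $1\leq i\leq m$, let $W^i(x)$ be the set of $w$ in the fiber of $x$ such that
\[
\limsup_{n\to\infty}\tfrac1n\log d(a^{-n}x,a^{-n}w)\leq-\lambda_i .
\]
Put $W^0(x)=\{x\}$, and let $W(x)$ be the set where this upper limit is negative. For $w\in W^i(x)$ define
\begin{equation}\label{defv}
v^i_x(w)=\lim_{n\to\infty}Da^n\,\pi^i\exp^{-1}_{a^{-n}x}(a^{-n}w)\in E^i(x).
\end{equation}

\begin{lemma}\label{coords}
The following hold for $x,y,z$ in an invariant conull set.
\begin{itemize}
\item[(a)] $W(x)=W^m(x)$. The limit \eqref{defv} exists, and $v^i_x$ vanishes exactly on $W^{i-1}(x)$.
\item[(b)] If $y=gw$ with $g\in U$ and $w\in W(x)$, there are isomorphisms $\tau_{xy}:E^l(y)\to E^l(x)$, for all $l$, satisfying $\tau_{xz}=\tau_{xy}\tau_{yz}$. If $w\in W^i(x)$, then $g^{-1}W^i(y)=W^i(x)$ and
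\[
v^i_x(g^{-1}w')=v^i_x(w)+\tau_{xy}v^i_y(w'),\qquad w'\in W^i(y).
\]
\item[(c)] These objects are measurable and $A$-equivariant.
\item[(d)] $W^i(x)$ is an immersed $C^1$ manifold, and $v^i_x$ is a $C^1$ submersion. If all $\lambda_l$ are positive, then $W(x)$ is open in the fiber and $v^m_x$ is $C^r$.
\end{itemize}
\end{lemma}

In the situation of (b) we write $g(x,y)=g$ and $v^i(x,y)=v^i_x(w)$. The element $g$ is unique because $U$ acts freely at almost every point of $G/\Gamma$.

\begin{proof}
Let $x_n=a^{-n}x$, and let $A_n$ be the derivative of $a^{-1}$ at $x_n$. Variation of constants gives the following fact. Suppose $z_n\in E^l(x_n)$ and $|z_{n+1}-A_nz_n|\leq\e^{-\sigma n+o(n)}$. If $\sigma\leq\lambda_l$, then $|z_n|\leq\e^{-\sigma n+o(n)}$. If $\sigma>\lambda_l$, then $Da^nz_n$ has a limit $z_\infty$, and $|z_n-Da^{-n}z_\infty|\leq\e^{-\sigma n+o(n)}$.

(a) Let $w\in W(x)$, $w\neq x$, and put $z_n=\exp_{x_n}^{-1}(a^{-n}w)$. The rate $t=-\limsup\frac1n\log|z_n|$ is positive, and it is finite by (T). The fact applies to each component of $z_n$ with $\sigma=(1+\kappa)t$. Components with $\lambda_l>t$ decay at a rate larger than $t$. For $\lambda_l\leq t$ the limit $z^l_\infty$ exists. It is zero if $\lambda_l<t$, and if it is zero the component again decays at a rate larger than $t$. Thus $t=\lambda_l$ for some $l$ with $z^l_\infty\neq0$. This proves (a).

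(b) The elements $a^{-n}ga^n$ are bounded. By (T), the splitting at $w$ obtained from the one at $y$ has the same backward growth rates and subexponential angles. So we may compare $x$ and $w$ within one fiber.

Let $P_n$ be the parallel transport from $a^{-n}w$ to $x_n$. It intertwines the two derivative cocycles up to exponentially small errors. The block of $P_n$ from $E^i$ to $E^l$ has size at most $\e^{o(n)}$, and up to such errors it evolves under a linear cocycle with the single exponent $\lambda_i-\lambda_l$. By variation of constants, it is exponentially small for $l\neq i$. For $l=i$, the maps $Da^n\pi^iP_nDa^{-n}$ converge on $E^i(w)$. Composing the limit with $Dg^{-1}$ defines $\tau_{xy}$.

Exponentially small errors do not affect this limit, because $E^i$ has a single exponent. This gives $\tau_{xz}=\tau_{xy}\tau_{yz}$. The formula for $v^i$ follows because displacements in exponential charts add up to quadratic errors.

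Neither limit changes when the sequence of fibers is conjugated by maps as in (T). This justifies comparing three points in one fiber, and it proves (c).

(d) By the stable manifold theorem \cite{Ruelle}, $W^i(x)$ is an immersed manifold. On its compact subsets, the maps $G_n=\exp_{x_n}^{-1}\circ\, a^{-n}$ have $C^1$ norm $O(\e^{(-\lambda_i+\epsilon)n})$ for every $\epsilon>0$. Write $G_{n+1}=f_n\circ G_n$. Two consecutive terms of \eqref{defv} differ by
\[
Da^{n+1}\pi^i(f_n-A_n)\circ G_n,
\]
whose $C^1$ norm is $O(\e^{(-\kappa\lambda_i+O(\epsilon))n})$. Hence $v^i_x$ is $C^1$. Its derivative at $x$ is $\pi^i$, so it is a submersion near $x$. By equivariance and recurrence it is a submersion everywhere.

Suppose all exponents are positive, and take $i=m$. The chain rule, (T) and induction on the order of the derivative give the same bound for $G_n$ in $C^s$, for every finite $s\leq r$. Every term in a derivative of $(f_n-A_n)\circ G_n$ contains either two derivatives of $G_n$, or one derivative of $G_n$ and a difference of values of $Df_n$. The same is true for the H\"older seminorm. So the series converges in $C^s$.
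\end{proof}

\subsection{Subordinate partitions}
We use the following form of the theorem of Ledrappier and Young \cite{LY1}. It was extended to $C^{1+\kappa}$ maps in \cite{Brown}, and to a non-compact setting in \cite{BRHW2}. The hypotheses of the latter are verified for $X$ in \cite{BRHW1}.

\begin{theorem}\label{LY}
Suppose $a$ is ergodic for $\mu$. On a conull set there is a measurable partition $\xi$ such that $a^{-1}\xi$ refines $\xi$, the partition $\bigvee_na^{-n}\xi$ is the partition into points, $\bigcup_n(a^n\xi)(x)=U\cdot W(x)$, and
\[
H(a^{-1}\xi\,|\,\xi)=h_\mu(a)<\infty .
\]
\end{theorem}

We also recall that the Haar measure on $G/\Gamma$ has entropy $h_0=\sum_{\beta(a)>0}\beta(a)\dim\fg^\beta$; see \cite{MT}.

\section{Transverse entropy}\label{entropy}

\subsection{Leaves and coordinates}
In Sections \ref{entropy} and \ref{secrigidity}, $a$ is an ergodic automorphism of a standard probability space $(\Omega,\mu)$, and $b$ is an automorphism commuting with $a$. We discard invariant null sets freely. The phrase \emph{with high probability} means on a set whose measure tends to $1$.

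For a measurable partition $\xi$, put $\xi_n=a^n\xi$. Let $\nu^n_x$ be the conditional measures on $\xi_n$, and write $\nu_x=\nu^0_x$. We call $\xi$ \emph{increasing} if $\xi_{-1}$ refines $\xi$ and $h(\xi):=H(\xi_{-1}|\xi)$ is finite. Birkhoff's theorem then gives
\begin{equation}\label{smb}
-\tfrac1n\log\nu_x(\xi_{-n}(x))\longrightarrow h(\xi)\quad\text{almost everywhere}.
\end{equation}
The \emph{leaf} of $x$ is $R(x)=\bigcup_n\xi_n(x)$. We call $\xi$ \emph{admissible} if, in addition, $\bigvee_n\xi_{-n}$ is the partition into points and $b$ permutes the leaves. We choose a measurable base point $s(x)\in\xi(x)$ that depends only on the atom.

\begin{definition}
A \emph{coordinate of exponent $\lambda>0$} consists of a measurable normed vector bundle $V$ on which $a$ and $b$ act linearly, together with measurable equivariant families $q(x,y)\in V(x)$ and $\tau_{xy}:V(y)\to V(x)$, defined for $y\in R(x)$, such that
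\[
\tau_{xx}=\mathrm{id},\qquad\tau_{xz}=\tau_{xy}\tau_{yz},\qquad q(x,z)=q(x,y)+\tau_{xy}q(y,z).
\]
We require that the norm and conorm of $a^n$ on $V(x)$ be $\e^{\lambda n+o(|n|)}$ as $n\to\pm\infty$, almost everywhere.
\end{definition}

A statement holds for \emph{almost every pair} if it holds for almost every $x$, all $n$, and $\nu^n_x$-almost every $y$. If $q$ vanishes for almost every pair, then it vanishes for all pairs in a conull set, as one sees by comparing two points with a third.

Let $q=(q_1,\dots,q_l)$ be a tuple of coordinates with exponents $\lambda_1,\dots,\lambda_l$. The \emph{kernel} of $q$ is the partition $\xi^q(x)=\{y\in\xi(x):q(x,y)=0\}$. It is generated by $\xi$ and the map $\theta(x)=q(s(x),x)$, so it is measurable. It is admissible if $\xi$ is, and $h(\xi^q)=H(\xi_{-1}|\xi^q)$. The \emph{transverse entropy} of $q$ is
\[
\delta(q)=h(\xi)-h(\xi^q).
\]

\subsection{The transverse entropy formula}
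The next lemma absorbs all subexponential errors.

\begin{lemma}\label{semi}
Let $\xi$ be increasing, let $\theta$ be a measurable map to a Polish space, and let $\cQ_n$ be finite partitions. Suppose that for $0\leq j<n$ there are maps $\theta_{n,j}$, measurable with respect to $\xi\vee a^j\cQ_n$, which converge to $\theta$ in probability as $n\to\infty$, uniformly in $j$. Then
\[
h(\xi)-H(\xi_{-1}\,|\,\xi\vee\theta)\leq\liminf_n\tfrac1nH(\cQ_n|\xi).
\]
\end{lemma}

\begin{proof}
The chain rule gives
\[
nh(\xi)=H(\xi_{-n}|\xi)\leq H(\cQ_n|\xi)+\sum_{j<n}H(\xi_{-1}\,|\,\xi\vee a^j\cQ_n).
\]
Given $\epsilon>0$, choose a finite partition $\mathcal P$ of the target, with boundaries that are null for the law of $\theta$, such that $H(\xi_{-1}|\xi\vee\theta^{-1}\mathcal P)\leq H(\xi_{-1}|\xi\vee\theta)+\epsilon$. By Fano's inequality, $H(\theta^{-1}\mathcal P|\xi\vee a^j\cQ_n)\to0$ uniformly in $j$. So for large $n$, every term of the sum is at most $H(\xi_{-1}|\xi\vee\theta)+2\epsilon$.
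\end{proof}

\begin{theorem}[Transverse entropy formula]\label{formula}
Let $\xi$ be admissible, and put
\[
m_t(x)=\nu_x\{y:|q_i(x,y)|\leq\e^{-\lambda_it}\text{ for all }i\}.
\]
Then $-\frac1t\log m_t\to\delta(q)$ in probability. Moreover $\delta(q)\leq\sum_i\lambda_i\dim V_i$.
\end{theorem}

\begin{proof}
Write $h=h(\xi)$, $h'=h(\xi^q)$ and $\delta=h-h'$. Let $\nu'_x$ be the conditional measures on $\xi^q$, and fix $\epsilon>0$.

\emph{Upper bound.} This is the counting argument of \cite[Section 10]{LY2} and \cite[Section 4]{Tong2}. Let $G_n$ be the set of $y$ with the following properties:
\begin{itemize}
\item $\nu_y(\xi_{-n}(y))\geq\e^{-n(h+\epsilon)}$ and $\nu'_y(\xi_{-n}(y))\leq\e^{-n(h'-\epsilon)}$;
\item at least half of the $\nu_y$-mass of $\xi_{-n}(y)$ consists of points $z$ with $|q_i(y,z)|\leq\e^{-\lambda_i(1-\epsilon)n}$ for all $i$.
\end{itemize}
Then $\mu(G_n)\to1$. This follows from \eqref{smb} and from $q(y,z)=a^{-n}q(a^ny,a^nz)$, since the law of $(a^ny,a^nz)$ does not depend on $n$.

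With high probability, half of the mass of $\nu'_x$ consists of points $y\in G_n$ at which $\|\tau_{xy}\|\leq\e^{\epsilon\lambda_in}$ on each $V_i$. These points meet at least $\frac12\e^{n(h'-\epsilon)}$ atoms of $\xi_{-n}$. For them $q(x,z)=\tau_{xy}q(y,z)$. Therefore $m_{(1-2\epsilon)n}(x)\geq\frac14\e^{-n(\delta+2\epsilon)}$. As $\epsilon$ is arbitrary,
\begin{equation}\label{upper}
-\tfrac1t\log m_t\leq\delta+o(1)\quad\text{in probability}.
\end{equation}

\emph{Lower bound.} Identify $V(s(x))$ measurably with $\R^d$, and let $\theta(x)=q(s(x),x)$. Cut the cube $[-n,n]^d$ into boxes whose sides in $V_i$ are $\e^{-\lambda_i(1+\epsilon)n}$. Let $\cQ_n$ be the pullback under $\theta$ of these boxes and of the complement of the cube.

Let $x'=a^jx$ with $0\leq j<n$, and let $z$ be the center of the box containing $\theta(x)$. The vector
\[
\theta_{n,j}(x')=q(s(x'),a^js(x))+\tau_{s(x'),a^js(x)}\,a^jz
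\]
is determined by the atom of $\xi\vee a^j\cQ_n$ containing $x'$. It differs from $\theta(x')$ by
\[
\tau_{s(x'),x'}\;a^j\;\tau_{x,s(x)}\,(z-\theta(x)).
\]
The laws of the norms of the two holonomies do not depend on $n$ or $j$. With high probability, $\|a^j|_{V_i}\|\leq\e^{\lambda_i(1+\epsilon/2)n}$ for all $j<n$. So Lemma \ref{semi} applies, and $\liminf\frac1nH(\cQ_n|\xi)\geq\delta$. Counting the boxes and letting $\epsilon\to0$ gives $\delta\leq\sum\lambda_i\dim V_i$.

Put $I_n(x)=-\frac1n\log\nu_x(\cQ_n(x))$. These functions are uniformly integrable because $\log\#\cQ_n=O(n)$. By \eqref{upper}, $I_n\leq(1+\epsilon)\delta+o(1)$ in probability. Since $\liminf\int I_n\geq\delta$, we obtain $\limsup\int(\delta-I_n)^+\leq\epsilon\delta$.

Where $\tau_{s(x),x}$ is bounded, the set defining $m_{(1+\epsilon)n}(x)$ is covered by a bounded number of boxes near the box of $x$. The ratio of their total $\nu_x$-mass to the mass of the box of $x$ has bounded integral. Hence $-\frac1n\log m_{(1+\epsilon)n}\geq I_n-o(1)$ in probability. Since $m_t$ is monotone in $t$ and $\epsilon$ is arbitrary, the theorem follows.
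\end{proof}

\subsection{Increments}
A norm on $V_i$ is \emph{adapted} if $a$ multiplies lengths by factors in $[\e^{\lambda_i/2},\e^{2\lambda_i}]$. A Lyapunov norm is adapted and has the same exponent. Given adapted norms, put
\[
B_j(x)=\{y\in R(x):|a^jq_i(x,y)|\leq1\text{ for all }i\},\qquad j\in\Z .
\]

\begin{lemma}\label{incr}
Let $j<j'$, and let $Y_n$ be uniformly bounded functions with
\[
0\leq Y_n(x)\leq\log\frac{\nu^n_x(B_j(x))}{\nu^n_x(B_{j'}(x))} .
\]
Then $\limsup_L\frac1L\sum_{n<L}\int Y_n\,d\mu\leq(j'-j)\delta(q)$.
\end{lemma}

\begin{proof}
We have $\nu^n_{a^nx}(B_j(a^nx))=\nu_x(B_{n+j}(x))$. Telescoping gives
\[
\sum_{n<L}Y_n(a^nx)\leq-(j'-j)\log\nu_x(B_{L+j'}(x)).
\]
Divided by $L$, the right side tends to $(j'-j)\delta(q)$ in probability, by Theorem \ref{formula}. Divided by $L$, the left side is uniformly bounded. Now integrate.
\end{proof}

\section{Rigidity of dependent coordinates}\label{secrigidity}

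In this section $\xi$ is admissible, and every $b$-invariant function is constant on leaves. We consider two coordinates.
\begin{itemize}
\item The coordinate $u$ takes values in a fixed Euclidean space $\fu$. On it $\tau$ and $b$ act trivially, and $a$ acts by a scalar $\e^\beta>1$.
\item The coordinate $v$ has exponent $\lambda$ and takes values in a line bundle $V$. The maps $a$, $b$ and $\tau$ preserve an orientation of $V$.
\end{itemize}
We fix an adapted norm $|\cdot|$ on $V$. The sets $B_j(x)$ refer to the tuple $(u,v)$ unless stated otherwise.

\begin{theorem}\label{rigidity}
Suppose that $u$ does not vanish for almost every pair, and that $v(x,y)=0$ implies $u(x,y)=0$. Then $\lambda=\beta$, and there is a line in $\fu$ that contains $u(x,y)$ for almost every pair.
\end{theorem}

\subsection{The isometric case}

\begin{proposition}\label{isometric}
Let $q=u$, or let $q=(u,v)$ and suppose that $V$ has a $b$-invariant measurable norm. Then there are subspaces $\Pi_x\subset\fu\times V(x)$ such that $a\Pi_x=\Pi_{ax}$, such that $q(x,y)\in\Pi_x$ for almost every pair, and such that
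\[
\delta(q)\geq\beta\dim(\Pi_x\cap\fu)+\lambda\dim\mathrm{pr}_V(\Pi_x).
\]
In particular, $\delta(u)>0$ unless $u$ vanishes for almost every pair.
\end{proposition}

\begin{proof}
We treat $q=(u,v)$. For $q=u$, omit $V$.

\emph{Step 1: the holonomies are trivial.} Trivialize $V$ by the positive unit vectors of the invariant norm. Then $b$ acts trivially. The multiplier of $a$ is $b$-invariant, hence constant on leaves. So the positive numbers $\tau_{xy}$ satisfy $\tau_{ax,ay}=\tau_{xy}$.

For $y\in\xi(x)$ we have $\log\tau_{xy}=\phi(y)-\phi(x)$, where $\phi(x)=\log\tau_{s(x),x}$. If $y$ has law $\nu_x$, then $a^{-n}y$ has law $\nu^{-n}_{a^{-n}x}$. Since the partitions $\xi_{-n}$ increase to the partition into points, $\phi(a^{-n}y)-\phi(a^{-n}x)\to0$ in probability. Hence $\tau=1$, and $q$ is a $b$-invariant additive cocycle with values in $\R^d=\fu\times\R$.

\emph{Step 2: a limit measure.} Let $\sigma^n_x$ be the image of $\nu^n_x$ under $q(x,\cdot)$. Let $\rho(z)$ be the probability density on $\R^d$ proportional to $\e^{-|z|}$. Give $\Omega\times\R^d$ the measure $\mu\otimes\rho\,dz$, and partition it into the sets
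\[
\{(y,z+q(x,y)):y\in\xi_n(x)\}.
\]
These partitions become coarser as $n$ grows. The conditional law of the second variable on the atom of $(x,z)$ is proportional to $\rho$ times the translate of $\sigma^n_x$ by $z$. By the reverse martingale theorem, these laws converge weakly, almost everywhere, to the conditional law given the tail $\sigma$-algebra $\mathcal T$.

The function $\rho(z+\cdot)/\rho$ is continuous and bounded above and below. Therefore, for almost every $x$, the measures $\sigma^n_x/\sigma^n_x(\rho)$ converge vaguely to a Radon measure $\sigma_x$ with $\sigma_x(\rho)=1$. The conditional law given $\mathcal T$ at $(x,z)$ is proportional to $\rho$ times the translate of $\sigma_x$ by $z$. We record three properties.
\begin{itemize}
\item[(i)] If $y\in R(x)$, then $\sigma_x$ is proportional to the translate of $\sigma_y$ by $q(x,y)$. This is because $\nu^n_x=\nu^n_y$ for large $n$.
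\item[(ii)] $\sigma_{ax}$ is proportional to $a_*\sigma_x$. This is because $\sigma^{n+1}_{ax}=a_*\sigma^n_x$.
\item[(iii)] $\sigma_{bx}=\sigma_x$. Indeed, modulo null sets, $\mathcal T$ consists of the sets saturated by the relation $(x,z)\sim(y,z+q(x,y))$, $y\in R(x)$. The map $b\times\mathrm{id}$ preserves this relation, the measure and the second variable.
\end{itemize}

\emph{Step 3: homogeneity.} By (iii), $\sigma_x$ is constant on leaves. Let $\Pi_x$ be the closed group of translations that preserve $\sigma_x$ up to a scalar. By (i), $q(x,y)\in\Pi_x$. So $\Pi_x$ carries every $\sigma^n_x$, and hence carries $\sigma_x$. It follows that $\sigma_x$ is $\e^{\chi_x}$ times a Haar measure on $\Pi_x$, for a homomorphism $\chi_x:\Pi_x\to\R$.

Consider the distance from $0$ to the other components of $\Pi_x$, and the reciprocal of the norm of $\chi_x$ on the identity component. Both lie in $(0,\infty]$. By (ii), their values at $a^nx$ tend to infinity in probability. Since $a$ preserves $\mu$, both are infinite. Thus $\Pi_x$ is a subspace, and $\sigma_x$ is a Lebesgue measure on it.

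\emph{Step 4: entropy.} Regard $B_j(x)$ as a convex subset of $\R^d$. Its boundary is $\sigma_x$-null, so
\[
\log\frac{\nu^n_x(B_0(x))}{\nu^n_x(B_1(x))}\longrightarrow Z(x):=\log\frac{\sigma_x(B_0(x))}{\sigma_x(B_1(x))} .
\]
The function $Z$ is bounded, and Lemma \ref{incr} gives $\delta(q)\geq\int Z$. The $n$-th Birkhoff sum of $Z$ is $\log(\sigma_x(B_0(x))/\sigma_x(B_n(x)))$. By Fubini's theorem, this is at least
\[
n\big(\beta\dim(\Pi_x\cap\fu)+\lambda\dim\mathrm{pr}_V(\Pi_x)\big)-o(n).\qedhere
\]
\end{proof}

\subsection{Two lemmas on measures of boxes}
The first lemma transfers the lower bound of Theorem \ref{formula} from $\nu_x$ to an arbitrary family of measures.

\begin{lemma}\label{transfer}
Let $q$ be $u$ or $v$, and let $\epsilon>0$. The following holds for all large $T$. For every measurable family of probability measures $m_x$ on $R(x)$ that is constant on the atoms of $\xi$, the inequality
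\[
m_x\{y\in B_0(x):|a^Tq(x,y)|\leq1\}\leq\e^{-(\delta(q)-\epsilon)T}\,m_x(B_{-1}(x))
\]
holds on a set of measure at least $1-\epsilon$.
\end{lemma}

\begin{proof}
Use the chart $\theta(y)=(u,v)(s(x),y)$ on $R(x)$, and let $\theta_q$ be its $q$-component. In this chart, the box $B_0(x)$ lies in the interior of $B_{-1}(x)$. So a set of measure $1-\epsilon/2$ is a finite union of sets $D$ with the following property: there is a fixed box $B_D$ such that $B_0(x)\subset B_D\subset B_{-1}(x)$ for all $x\in D$.

By Theorem \ref{formula}, there are radii $t_T$ and sets $G_T$ with $\mu(G_T)\to1$ such that, for $x\in G_T$,
\begin{gather*}
\{|a^Tq(x,\cdot)|\leq1\}\subset\{|\theta_q-\theta_q(x)|\leq t_T\},\\
\nu_x\{|\theta_q-\theta_q(x)|\leq2t_T\}\leq\e^{-(\delta(q)-\epsilon/2)T}.
\end{gather*}
Fix an atom, with conditional measure $\nu$ and given measure $m$. If $m(B_D)=0$, the inequality is trivial on $D$. Otherwise Fubini's theorem gives
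\[
\int_{D\cap G_T}\frac{m(B_D\cap\{|\theta_q-\theta_q(x)|\leq t_T\})}{m(B_D)}\,d\nu(x)\leq\e^{-(\delta(q)-\epsilon/2)T}.
\]
By Markov's inequality, the desired inequality fails on a subset of $D\cap G_T$ of measure at most $\e^{-\epsilon T/2}$. The sets $D$ and $G_T$ do not depend on $m$, so the lemma follows.
\end{proof}

The second lemma says that if $v$ locates $u$ at some scale, then it rarely fails to do so at a smaller scale. We write $B(\cdot,\cdot)$ for closed balls.

\begin{lemma}\label{cover}
Let $m$ be a probability measure on $\fu\times\R$, and let $0<c\leq1/100$. Let $S$ be a set of points $(u,v)$, each of which admits radii $0<t'\leq t/100$ with
\begin{align}
m(B(u,1)\times B(v,t))&\leq K_1\,m(B(u,\tfrac c{100})\times B(v,\tfrac t{100})),\label{cov1}\\
m(B(u,c)\times B(v,t'))&\leq K_2^{-1}m(B(u,\tfrac1{100})\times B(v,\tfrac{t'}{100})).\label{cov2}
\end{align}
Then $S$ has outer measure at most $C_0K_1/K_2$, where $C_0$ depends only on $\dim\fu$.
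\end{lemma}

\begin{proof}
We may assume that the radii are bounded. Cut $\fu$ into cubes $D$ of diameter $c$, and let $S_D$ be the part of $S$ over $D$. By Vitali's lemma, there are points $(u_i,v_i)\in S_D$ for which the intervals $B(v_i,t_i/100)$ are disjoint, and $S_D$ splits into sets $S_i$ on which $t\leq2t_i$ and $|v-v_i|\leq3t_i/100$.

Apply Vitali's lemma again within $S_i$. We obtain points $(u_j,v_j)\in S_i$ for which the intervals $B(v_j,t_j'/100)$ are disjoint and the boxes $B(u_j,c)\times B(v_j,t'_j)$ cover $S_i$. The boxes $B(u_j,1/100)\times B(v_j,t'_j/100)$ are disjoint and lie in $B(u_i,1)\times B(v_i,t_i)$. By \eqref{cov2} and then \eqref{cov1},
\[
m(S_i)\leq\frac{K_1}{K_2}\,m(B(u_i,\tfrac c{100})\times B(v_i,\tfrac{t_i}{100})).
\]
For fixed $D$, the boxes on the right are disjoint and lie over the $c$-neighborhood of $D$. These neighborhoods have bounded overlap. Summing over $i$ and $D$ proves the lemma.
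\end{proof}

\subsection{An invariant norm}

\begin{proposition}\label{norm}
Under the hypotheses of Theorem \ref{rigidity}, $V$ has a $b$-invariant measurable norm.
\end{proposition}

\begin{proof}
The coordinates $v$ and $(u,v)$ have the same kernel, so $\delta:=\delta(v)=\delta(u,v)$. By Proposition \ref{isometric}, $\delta':=\delta(u)>0$. For $k\in\Z$, the norm $|v|_k=|b^kv|$ is adapted. Write $|\cdot|_k=\e^{\ell_k(x)}|\cdot|$ on $V(x)$, and put
\[
M^n_k(i,j)=\nu^n_x\{y:|a^iu(x,y)|\leq1,\ |a^jv(x,y)|_k\leq1\}.
\]
Fix $J$ with $\e^{J\beta}\geq100$ and $\e^{J\lambda/2}\geq100$. We take $\epsilon$ small and then $T$ large, both independently of $k$. For events indexed by $n\geq0$, the \emph{mean probability} is the upper limit of the Ces\`aro averages of their measures.

\emph{Step 1.} We claim that the inequality
\begin{equation}\label{first}
M^n_0(0,T)\leq\e^{\delta'T/4}M^n_0(T+J,T+J)
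\end{equation}
fails with mean probability less than $1/100$. Apply Lemma \ref{transfer} to $v$ and $m_x=\nu^n_x$. It gives $\log(M^n_0(-1,-1)/M^n_0(0,T))\geq(\delta-\epsilon)T$ on a set $F_n$ of measure at least $1-\epsilon$. (If $\delta=0$, omit this term below.) Let $F_n'$ be the set where \eqref{first} fails. Then
\[
(\delta-\epsilon)T\,1_{F_n}+\tfrac14\delta'T\,1_{F'_n}\leq\log\frac{M^n_0(-1,-1)}{M^n_0(T+J,T+J)} .
\]
By Lemma \ref{incr}, the mean probability of $F'_n$ is at most
\[
\frac{(T+J+1)\delta-(1-\epsilon)(\delta-\epsilon)T}{\delta'T/4}.
\]
This is less than $1/100$ for small $\epsilon$ and large $T$.

\emph{Step 2.} We claim that, for every $k$, the inequality
\begin{equation}\label{second}
M^n_k(T,0)\leq\e^{-\delta'T/2}M^n_k(J,J)
\end{equation}
fails with mean probability less than $1/100$. Let $m'_x$ be the conditional measures on $b^k\xi_n$. The atoms $(b^k\xi_n)(x)$ exhaust $R(x)$ as $n\to\infty$, so $m'_x=m'_{s(x)}$ with high probability. Apply Lemma \ref{transfer} to $u$ and the family $m'_{s(x)}$, and pull back by $b^k$. We obtain
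\[
M^n_k(T,0)\leq\e^{-(\delta'-\epsilon)T}M^n_k(-1,-1)
\]
outside a set of measure $\epsilon+o(1)$. By Lemma \ref{incr} for the norm $|\cdot|_k$, the inequality $M^n_k(-1,-1)\leq\e^{\delta'T/4}M^n_k(J,J)$ fails with mean probability at most $4(J+1)\delta/(\delta'T)$. Taking $\epsilon<\delta'/4$ proves the claim.

\emph{Step 3.} Fix $k$, and choose $n$ such that \eqref{first} and \eqref{second} both hold on a set of measure at least $9/10$. Let $S$ be the part of this set where $\ell_k\geq C_1:=2\lambda T+\log100$.

On each atom of $\xi_n$, push $\nu^n_x$ to $\fu\times\R$ by the chart $(u,v)$ centered at a base point of the atom. Let $t$ and $t'$ be the radii, in this chart, of the intervals $\{|a^Tv(x,\cdot)|\leq1\}$ and $\{|v(x,\cdot)|_k\leq1\}$. On $S$ we have $t'\leq t/100$. Moreover \eqref{first} and \eqref{second} give \eqref{cov1} and \eqref{cov2}, with
\[
c=\e^{-\beta T},\qquad K_1=\e^{\delta'T/4},\qquad K_2=\e^{\delta'T/2}.
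\]
Lemma \ref{cover} gives $\mu(S)\leq C_0\e^{-\delta'T/4}<1/100$ for large $T$. Hence $\mu\{\ell_k\geq C_1\}\leq0.11$ for every $k\in\Z$. Since $\ell_{-k}=-\ell_k\circ b^{-k}$, we obtain
\[
\mu\{|\ell_k|\leq C_1\}\geq\tfrac34\qquad\text{for all }k.
\]

\emph{Step 4.} We finish with the argument behind Schmidt's coboundary criterion \cite{Schmidt}. The map $\tilde b(x,t)=(bx,t+\ell_1(x))$ preserves $\mu\otimes dt$. Let $F$ be the indicator function of $\Omega\times[-C_1-1,C_1+1]$. Then $\langle F\circ\tilde b^k,F\rangle\geq3/2$ for all $k$. So the ergodic averages of $F$ converge in $L^2$ to a nonzero invariant function $\bar F\geq0$, which is integrable by Fatou's lemma.

The set where $0<\int\bar F(x,t)\,dt<\infty$ is $b$-invariant and has positive measure. On it, the least median $\phi(x)$ of $\bar F(x,\cdot)$ satisfies $\phi(bx)=\phi(x)+\ell_1(x)$. So $\e^{-\phi}|\cdot|$ is a $b$-invariant norm over this set. Since $a$ is ergodic and commutes with $b$, we can transport this norm to almost every point by powers of $a$.
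\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Proposition \ref{norm}, we may apply Proposition \ref{isometric} to $(u,v)$. We have $\mathrm{pr}_V(\Pi_x)\neq0$, since otherwise $v$, and hence $u$, would vanish. Theorem \ref{formula} then gives
\[
\lambda\geq\delta(v)=\delta(u,v)\geq\beta\dim(\Pi_x\cap\fu)+\lambda .
\]
So $\Pi_x$ is the graph of a linear map $L_x:V(x)\to\fu$, and $L_x\neq0$ because $u$ does not vanish. Equivariance gives $L_{a^nx}\circ a^n=\e^{n\beta}L_x$. The law of $\|L_{a^nx}\|$ does not depend on $n$, so $\lambda=\beta$. The image of $L_x$ is an $a$-invariant function of $x$, so it is a fixed line.
\end{proof}

\section{Proof of Theorem \ref{resonance}}\label{secresonance}

Fix a root $\beta$. Choose $b\in\ker\beta$ on which no root vanishes, other than the multiples of $\beta$. By Moore's theorem, $b$ is ergodic on $G/\Gamma$.

\subsection{Reduction to multiplicity one}
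Let $\hat X\to X$ be the bundle whose fiber over $x$ is the product of the manifolds of oriented complete flags in the spaces $E^\lambda(x)$. Its fibers are compact and $A$ is abelian, so $\mu$ lifts to an $A$-invariant ergodic measure $\hat\mu$.

By \cite{PS}, every element of $A$ outside countably many affine hyperplanes is ergodic for $\hat\mu$. Choose such an element $a$ as in Section \ref{geometry}, with $\beta(a)>0$. We take it so close to $b$ that every root $\beta'$ not proportional to $\beta$ has the same sign on $a$ as on $b$, and satisfies $|\beta'(a)|>2\beta(a)$.

Take $\xi$ from Theorem \ref{LY} and pull it back to $\hat X$. Refine it by the map $\theta(x,F)=\tau_{s(x),x}F$, where $F$ denotes the flags. This gives an admissible partition $\hat\xi$. Two points $(x,F)$ and $(y,F')$ are in the same leaf of $\hat\xi$ exactly when $y\in U\cdot W(x)$ and $\tau_{xy}F'=F$.

The map induced by $a^n$ on a fiber of $\hat X$ has Lipschitz constant $\e^{o(n)}$. So these fibers carry no entropy, and $h_{\hat\mu}(a)=h_\mu(a)$. For the same reason, Lemma \ref{semi} applies, exactly as in Theorem \ref{formula}, to the partitions $\cQ_n$ that cut the range of $\theta$ into $\e^{O(\epsilon n)}$ sets of diameter $\e^{-\epsilon n}$. Letting $\epsilon\to0$, we get
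\begin{equation}\label{full}
h(\hat\xi)=h(\xi)=h_{\hat\mu}(a).
\end{equation}
This step is a form of Ledrappier's invariance principle \cite{Led}.

\subsection{The displacements span the root spaces}
Let $\cE$ be the partition of $\hat X$ into ergodic components of $b$. Let $\cB$ be the partition into fibers over $G/\Gamma$. Both are $a$-invariant. They are independent, because $b$ is ergodic on $G/\Gamma$. Write $h_\cE$ for the entropy of $a$ on the factor $\cE$. The partition $\eta=\hat\xi\vee\cE$ is admissible, and $b$-invariant functions are constant on its leaves.

Let $\mathcal P$ be a finite generator of the factor $\cE$. Apply Lemma \ref{semi} with $\theta$ the $\mathcal P$-itinerary and $\cQ_n=\bigvee_{-n-\sqrt n\leq i\leq\sqrt n}a^i\mathcal P$. This gives $h(\eta)\geq h(\hat\xi)-h_\cE$. On the other hand, $h(\eta\vee\cB)$ is at most the entropy of $a$ relative to the factor $\cE\vee\cB$, which equals $h_{\hat\mu}(a)-h_\cE-h_0$. By \eqref{full},
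\begin{equation}\label{base}
h(\eta)-h(\eta\vee\cB)\geq h_0 .
\end{equation}

List the roots that are positive on $a$ so that $\beta_1(a)>\dots>\beta_l(a)$. Put $U_p=\exp\bigoplus_{i\leq p}\fg^{\beta_i}$. These are normal subgroups of $U$, and $U_p/U_{p-1}\cong\fg^{\beta_p}$. Let
\[
\eta^p(x)=\{y\in\eta(x):g(x,y)\in U_p\}.
\]
On the leaves of $\eta^p$, the class $u^p(x,y)$ of $g(x,y)$ modulo $U_{p-1}$ is a coordinate of exponent $\beta_p(a)$, and its kernel is $\eta^{p-1}$. Also $\eta^l=\eta$ and $\eta^0=\eta\vee\cB$.

Let $L^p\subset\fg^{\beta_p}$ be the smallest subspace that contains $u^p$ for almost every pair. By \eqref{base} and Theorem \ref{formula},
\[
\sum_p\beta_p(a)\dim\fg^{\beta_p}=h_0\leq\sum_p\delta(u^p)\leq\sum_p\beta_p(a)\dim L^p .
\]
Hence $L^p=\fg^{\beta_p}$ for every $p$. From now on, $p$ is the index with $\beta_p=\beta$, and $u=u^p$.

\subsection{Counting dimensions}
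On the leaves of $\eta^p$, the maps $\tau$ preserve the flags $F^i_k\subset E^i$. By Lemma \ref{coords}, $v^m$ is a coordinate on these leaves. Its class modulo the hyperplane of the flag is a coordinate with values in an oriented line bundle. On the kernel of that coordinate, $v^m$ takes values in the hyperplane, and we repeat. When $v^m$ vanishes we continue with $v^{m-1}$, and so on.

We obtain admissible partitions $\zeta^I=\eta^p,\zeta^{I-1},\dots,\zeta^0$. Each $\zeta^{j-1}$ is the kernel of a coordinate $v_j$ on $\zeta^j$, with values in one of the line bundles $F^i_k/F^i_{k-1}$. Exactly $\dim E^\beta$ of these coordinates have exponent $\beta(a)$. Two points in the same leaf of $\zeta^0$ project to points $x$ and $y=g(x,y)x$ of $X$.

Let $L_j\subset\fg^\beta$ be the smallest subspace that contains $u$ for almost every pair in the leaves of $\zeta^j$. Then $L_0\subset\dots\subset L_I=\fg^\beta$. If $L_j\neq L_{j-1}$, apply Theorem \ref{rigidity} on $\zeta^j$ to the coordinates $u\bmod L_{j-1}$ and $v_j$. It shows that $v_j$ has exponent $\beta(a)$ and that $\dim L_j=\dim L_{j-1}+1$. Therefore
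\[
\dim\fg^\beta-\dim L_0\leq\dim E^\beta .
\]

It remains to prove that $L_0\subset\fh$. Let $e_x$ be the $b$-ergodic component of $\mu$ at $x$. Let $S_x$ be its stabilizer in $U'=\exp(\fg^\beta\oplus\fg^{2\beta})$, where $\fg^{2\beta}$ may be zero. Then $S_{ax}=aS_xa^{-1}$.

Every orbit of $\mathrm{Ad}(a)$ in a Grassmannian converges to a fixed point. By recurrence and ergodicity, the Lie algebra of $S_x$ is therefore a constant, $\mathrm{Ad}(a)$-invariant subalgebra $\mathfrak s$. The distance, in $\mathrm{Lie}(U')$, from $0$ to the logarithms of the other components of $S_x$ is multiplied by at least $\e^{\beta(a)}$ under $a$. So it is infinite, and $S_x=\exp\mathfrak s$. Since $\mu=\int e_x\,d\mu$, we have $\mathfrak s\subset\fh$.

Now let $y=gx$ come from a pair in a leaf of $\zeta^0$. Then $e_y=e_x$. By the choice of $a$, we can write $g=g''g'$, where $g'\in U'$ and $b^{-k}g''b^k\to1$. The backward $b$-orbits of $y$ and $g'x$ are asymptotic, and $g'$ commutes with $b$. Hence $e_y=g'_*e_x$, so $g'\in\exp\mathfrak s$. Since $\mathfrak s$ is the sum of its intersections with the root spaces, $u(x,y)\in\mathfrak s\cap\fg^\beta$. This proves Theorem \ref{resonance}. \qed

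\section{Proof of Theorem \ref{classification}}\label{secclass}

\subsection{Exponents and atoms}
A $P$-invariant probability measure on $X$ projects to the Haar measure. Its $A$-ergodic components project to the Haar measure too, and they are $N$-invariant by the Mautner phenomenon. So the hypothesis provides an $AN$-invariant, $A$-ergodic measure $\mu$ that projects to the Haar measure and is not $G$-invariant. Let $\fh$ be the Lie algebra of its stabilizer.

Suppose $\beta>0$ and $0\neq Y\in\fh\cap\fg^{-\beta}$. Then $Y$ and its image under the Cartan involution generate a copy of $\mathfrak{sl}_2$ in $\fh$. The Weyl element of this copy maps $\fg^\beta$ onto $\fg^{-\beta}$. Thus every root space is either contained in $\fh$ or meets it trivially. It follows that $\fq=\mathrm{Lie}(P)+\fh$ is a subalgebra. It is proper, because the root spaces generate $\fg$. Let $Q\supset P$ be the corresponding parabolic subgroup. Theorem \ref{resonance} gives
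\[
v(G)\leq\dim G/Q=\sum_{\fg^\beta\not\subset\fq}\dim\fg^\beta\leq\sum_{\fg^\beta\not\subset\fq}\dim E^\beta\leq\dim M\leq v(G).
\]
So equality holds throughout. The exponents of $\mu$ are exactly the roots of $\fg/\fq$, with their multiplicities. The subgroup $Q$ is maximal, and so it corresponds to a single simple root $\beta_0$.

Choose $a$ as in Section \ref{geometry}, with $a^{-1}$ in the open positive Weyl chamber. List the roots of $\fg/\fq$ so that $\beta_1(a)>\dots>\beta_m(a)>0$. Then $E^i=E^{\beta_i}$ and $\beta_m=-\beta_0$. Put
\[
N_i=\exp\bigoplus_{j\leq i}\fg^{\beta_j},\qquad N^-=N_m .
\]
No nontrivial element of $N^-$ preserves $\mu$. Indeed, a nontrivial closed subgroup of $N^-$ normalized by $a$ has positive dimension.

The measure $\bar\mu=\int_Cc_*\mu\,dc$ is $Q$-invariant and $CA$-ergodic. For $\bar\mu$-almost every $x$, the set $W(x)$ is open in the fiber. Apply Poincar\'e recurrence to the relative product of $\bar\mu$ with itself over $G/\Gamma$. It shows that the fiber measure of $\bar\mu$ gives zero mass to $W(x)\setminus\{x\}$. Thus almost every $x$ is an atom of its fiber measure, and it is the only atom in $W(x)$. The mass of the atom is $CA$-invariant. So almost every fiber measure is uniform on $k$ points, for a fixed $k$.

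It follows that $\bar\mu$ has finitely many $A$-ergodic components, each of the form $c_*\mu$. The next subsection applies to each of them. Every $b\neq1$ in $A$ is ergodic for $\mu$, since it has finitely many ergodic components and the connected group $A$ permutes them.

\subsection{The structure of the leaves}
For $u\in N^-$, consider the $\mu$-probability that $uW(x)$ contains an atom of the fiber measure of $\mu$. It tends to $1$ as $u\to1$, because translations are continuous in measure and $W(x)$ is open. It is unchanged when $u$ is conjugated by $a$. Hence it equals $1$.

Denote this unique atom by $\varphi_u(x)$. The maps $\varphi_u$ preserve $\mu$. Almost everywhere, they satisfy $\varphi_{u'u}=\varphi_{u'}\varphi_u$, and $a'\varphi_u=\varphi_{a'ua'^{-1}}a'$ for $a'\in A$.

\begin{proposition}\label{linear}
There are measurable families of isomorphisms $\Lambda^i_x:\fg^{\beta_i}\to E^i(x)$ such that, for every $u\in N_i$ and almost every $x$,
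\[
\varphi_u(x)\in uW^i(x)\qquad\text{and}\qquad v^i(x,\varphi_ux)=\Lambda^i_x(u\bmod N_{i-1}).
\]
\end{proposition}

\begin{proof}
Let $\cS_i$ be the space of measurable sections of $E^i$ that are equivariant under $\ker\beta_i$. This group is ergodic, so evaluation at almost every point is injective on $\cS_i$. Hence $\dim\cS_i\leq\dim E^i=\dim\fg^{\beta_i}$. The element $a$ acts on $\cS_i$. By Oseledets' theorem and recurrence, all its eigenvalues have modulus $\e^{\beta_i(a)}$. For the same reason, a section of $E^i$ equivariant under $\ker\beta$ vanishes unless the root $\beta$ is proportional to $\beta_i$.

We first construct linear maps $\Lambda^i:\fg^{\beta_i}\to\cS_i$ by descending induction. The inclusion $\varphi_u(x)\in uW^i(x)$ holds for $i=m$. Assume it for $i$. For $u\in N_i$ put $s_u(x)=v^i(x,\varphi_ux)$. Then
\begin{equation}\label{cocycle}
s_{u'u}(x)=s_u(x)+\tau_{x,\varphi_ux}\,s_{u'}(\varphi_ux).
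\end{equation}
If $u\in\exp\fg^{\beta_j}$, $j\leq i$, then $s_u$ is equivariant under $\ker\beta_j$. So $s_u=0$ unless $\beta_j$ is $\beta_i$ or $2\beta_i$.

On $U'=\exp(\fg^{\beta_i}\oplus\fg^{2\beta_i})$, the formula
\[
(T_us)(x)=s_u(x)+\tau_{x,\varphi_ux}\,s(\varphi_ux)
\]
defines a right action by affine maps of $\cS_i$. It is measurable, hence smooth. Its derivative is an $a$-equivariant linear map from $\mathrm{Lie}(U')$ to $\mathfrak{gl}(\cS_i)\oplus\cS_i$. The eigenvalues of $a$ have modulus $1$ on the first summand and $\e^{\beta_i(a)}$ on the second. So the derivative vanishes on $\fg^{2\beta_i}$, and on $\fg^{\beta_i}$ it is a map $\Lambda^i$ into the translations.

By \eqref{cocycle}, $s_u=\Lambda^i(u\bmod N_{i-1})$ for all $u\in N_i$. In particular $s_u=0$ on $N_{i-1}$, and Lemma \ref{coords}(a) gives the inclusion for $i-1$.

We now prove by ascending induction that $\Lambda^i$ is injective, and hence bijective. Suppose $\Lambda^iY=0$ with $Y\neq0$, and let $u=\exp Y$. Then $\varphi_u(x)\in uW^{i-1}(x)$. Consider the sections $v^j(x,\varphi_ux)$ for $j=i-1,\dots,1$ in turn. Each is equivariant under $\ker\beta_i$, so it vanishes unless $\beta_j=2\beta_i$. In that case it equals $\Lambda^jY'$ for some $Y'\in\fg^{2\beta_i}$, by the induction hypothesis. We then replace $u$ by $u\exp(-Y')$, which makes the section vanish and still commutes with $\ker\beta_i$.

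In the end $\varphi_u(x)=ux$ almost everywhere, with $1\neq u\in N^-$. Then $u$ preserves $\mu$, which is impossible. So $\Lambda^i$ is bijective, and evaluating at $x$ gives $\Lambda^i_x$.
\end{proof}

\subsection{Smoothness of the projection}
Lift $\bar\mu$ to $G\times M$, and let $o$ be the base point of $G/Q$. By $Q$-invariance, the fiber measure over $g$ depends only on $z=g^{-1}o$. Call it $m_z$. We choose $m_z$ on a $\Gamma$-invariant conull set so that it has $k$ atoms and $m_{\gamma z}=\alpha(\gamma)_*m_z$.

Let $\cG\subset G/Q\times M$ be the support of $\int\delta_z\otimes m_z\,dz$. Let $S\subset M$ be the set of $p$ such that, for some $z$, the point $p$ is an atom of $m_z$ and $(z,p)\in\cG$. The set $\cG$ is compact, the set $S$ is analytic, and both are $\Gamma$-invariant. If $x$ is the class of $(g,p)$, we regard $W^i(x)$ as a subset of $M$.

\begin{lemma}\label{conull}
For almost every $x$, the set $S$ has full Lebesgue measure in $W^i(x)$, for every $i$.
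\end{lemma}

\begin{proof}
For $i=0$ this says that $p\in S$. Assume it for $i-1$. For almost every $x$ and almost every $Y\in\fg^{\beta_i}$, the statement then holds at $y=\varphi_{\exp Y}(x)$. By Lemma \ref{coords} and Proposition \ref{linear}, $W^{i-1}(y)$ is the level set of $v^i_x$ over $\Lambda^i_xY$. Since $\Lambda^i_x$ is an isomorphism and $v^i_x$ is a $C^1$ submersion, Fubini's theorem completes the induction.
\end{proof}

On the open cell $N^-o$, define $F(u^{-1}o)=u\bmod N_{m-1}\in\fg^{-\beta_0}$. For $x$ the class of $(g,p)$, put $f_{g,p}=(\Lambda^m_x)^{-1}v^m_x$. By Lemma \ref{coords}(d), this is a $C^r$ map on the open set $W(x)\subset M$, and it vanishes at $p$. For almost every $(g,p)$,
\begin{equation}\label{identity}
F(gz')=f_{g,p}(p')\quad\text{whenever }(z',p')\in\cG,\ gz'\in N^-o,\ p'\in W(x).
\end{equation}
Indeed, Proposition \ref{linear} gives this for almost every such $(z',p')$, because $\varphi_u(x)$ is the only atom in $uW(x)$. It extends to the support by continuity.

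\begin{proposition}\label{graph}
For almost every $(g,p)$, the part of $\cG$ over some neighborhood of $p$ is the graph of a $C^r$ map from that neighborhood to $G/Q$.
\end{proposition}

\begin{proof}
By $Q$-invariance and Fubini's theorem, we may assume that \eqref{identity} holds at $(qg,p)$ for almost every $q\in Q$.

The Killing form identifies $T_o^*(G/Q)$ with the nilradical of $\fq$. Under this identification, the components of $dF$ at $o$ span $\fg^{\beta_0}$. The simple root spaces generate $\mathrm{Lie}(N)$, so $\fg^{\beta_0}$ generates the nilradical as a $Q$-module. We can therefore choose $q_1,\dots,q_l\in Q$ such that \eqref{identity} holds at each $(q_ig,p)$ and
\[
\Phi(z)=(F(q_1z),\dots,F(q_lz))
\]
is an embedding near $o$.

We claim that $(z',p)\in\cG$ implies $gz'=o$. By \eqref{identity}, $F(qgz')=0$ for almost every $q\in Q$ with $qgz'\in N^-o$. By continuity this holds for every such $q$. The orbit $Qgz'$ meets the open cell, because $G=QN^-Q$. Since $a^{-1}\in Q$ contracts the cell to $o$, the orbit contains points $z''$ arbitrarily near $o$. For these, $\Phi(z'')=0=\Phi(o)$. So $z''=o$, and hence $gz'=o$.

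By compactness of $\cG$, there is a neighborhood $B$ of $p$ such that $gz'$ is near $o$ for all $(z',p')\in\cG$ with $p'\in B$. Shrinking $B$, we get from \eqref{identity}
\[
\Phi(gz')=(f_{q_1g,p}(p'),\dots,f_{q_lg,p}(p')).
\]
So $z'$ is a $C^r$ function of $p'$. By Lemma \ref{conull}, we may assume that $S$ is dense in $B$. The projection of $\cG$ to $M$ is closed and contains $S$, so it contains $B$.
\end{proof}

\subsection{The covering map}
Let $O_1$ be the set of points of $M$ having a neighborhood in which $S$ is conull and over which $\cG$ is the graph of a $C^r$ map. This set is open and $\Gamma$-invariant, and $\cG$ defines an equivariant $C^r$ map $\psi:O_1\to G/Q$. By Lemma \ref{conull} and Proposition \ref{graph}, $O_1$ contains the atoms of almost every $m_z$. So the image of $\psi$ has full measure.

Since $\dim M=\dim G/Q$, Sard's theorem shows that the set $O\subset O_1$ of regular points of $\psi$ is nonempty. It is open and invariant. We restrict $\psi$ to $O$, where it is a local diffeomorphism.

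The set $\psi(O\setminus S)$ is null. For $z$ outside it, every point of $\psi^{-1}(z)$ is an atom of $m_z$. Thus $\#\psi^{-1}(z)\leq k$ almost everywhere. This cardinality is lower semicontinuous, so it is at most $k$ everywhere. The set where it attains its maximum is open, nonempty and $\Gamma$-invariant. Since $\Gamma$ acts minimally on $G/Q$, this set is all of $G/Q$.

A local homeomorphism whose fibers have constant finite cardinality is a covering. Hence $O$ is compact. As $M$ is connected, $O=M$. This proves Theorem \ref{classification}, and with it the Main Theorem. \qed

\begin{thebibliography}{99}
\footnotesize
\bibitem{ABZ} J. An, A. Brown, Z. Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, arXiv:2411.13858.
\bibitem{Brown} A. Brown, \emph{Smoothness of stable holonomies inside center-stable manifolds}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem{BFH1} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
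\bibitem{BFH2} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, Geom. Funct. Anal. (2026); arXiv:2105.14541.
\bibitem{BRHW1} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).
\bibitem{BRHW2} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023); arXiv:1610.09997.
\bibitem{BRHW3} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors, and $C^0$-rigidity}, preprint, 2024.
\bibitem{CZ} S. Cantat, A. Zeghib, \emph{Holomorphic actions, Kummer examples, and Zimmer program}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{KKRH} B. Kalinin, A. Katok, F. Rodriguez Hertz, \emph{Nonuniform measure rigidity}, Ann. of Math. 174 (2011).
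\bibitem{KS} A. Katok, R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996).
\bibitem{Led} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{LY1} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).
\bibitem{LY2} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985).
\bibitem{LMR} A. Lubotzky, S. Mozes, M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).
\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{MT} G. A. Margulis, G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).
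\bibitem{Pec} V. Pecastaing, \emph{Projective and conformal closed manifolds with a higher-rank lattice action}, Math. Ann. (2024).
\bibitem{PS} C. Pugh, M. Shub, \emph{Ergodic elements of ergodic actions}, Compositio Math. 23 (1971).
\bibitem{RHW} F. Rodriguez Hertz, Z. Wang, \emph{Real-analytic actions of lattices in $\mathrm{SL}(n,\R)$ on compact $n$-manifolds}, arXiv:2611.27055.
\bibitem{Ruelle} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).
\bibitem{Schmidt} K. Schmidt, \emph{Cocycles on ergodic transformation groups}, Macmillan, 1977.
\bibitem{Stuck} G. Stuck, \emph{Low dimensional actions of semisimple groups}, Israel J. Math. 76 (1991).
\bibitem{Tong2} Y. Tong, \emph{Ledrappier--Young entropy formula for $C^1$ diffeomorphisms with dominated splitting. Part 2: entropy formulas and measure dimension}, arXiv:2606.13384.
\bibitem{Tong3} Y. Tong, \emph{Ledrappier--Young entropy formula for $C^1$ diffeomorphisms with dominated splitting. Part 3: full formula with arbitrary multiplicities}, arXiv:2610.31086.
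\bibitem{Zimmer} R. J. Zimmer, \emph{Actions of semisimple groups and discrete subgroups}, Proceedings of the International Congress of Mathematicians, Berkeley, 1986.
\end{thebibliography}

\end{document}
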